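# On holomorphic curves in non-Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the logarithmic Bloch–Ochiai theorem on an arbitrary compact complex manifold, for one-forms which either span the cotangent space at some point or are closed. Without such a hypothesis the theorem is false in every dimension $\geq4$. It follows that the conjectures of Bloch and Lang hold on all manifolds with trivial logarithmic tangent bundle, in particular on all compact quotients of complex Lie groups by discrete subgroups.

## Introduction

Let $X$ be a connected compact complex manifold of dimension $n$, and let $D$ be a simple normal crossing divisor on $X$, possibly empty. We write $\mathcal M(X)$ for the field of meromorphic functions. A holomorphic curve is *Zariski dense* if no proper analytic subset of $X$ contains it.

**Main Theorem.** *Suppose that there is a Zariski dense holomorphic curve $f:\mathbf C\to X\setminus D$. Let $\mathfrak a$ be a linear subspace of $H^0(X,\Omega^1_X(\log D))$.*

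(i) *If $\mathfrak a$ spans the cotangent space at some point of $X\setminus D$, then $\dim\mathfrak a=n$. Moreover, there is a holomorphic map $a:X\setminus D\to A$ to a semi-Abelian variety, meromorphic on $X$, which induces an isomorphism $\mathbf C(A)\cong\mathcal M(X)$.*

(ii) *If the forms in $\mathfrak a$ are closed, then $\dim\mathfrak a\le n$.*

The manifold need not be Kähler, and the forms in (i) need not be closed. Example (3.2) gives compact fourfolds with a Zariski dense entire curve and arbitrarily many holomorphic one-forms. It also shows that in (i) it is not enough to span a hyperplane.

Call a pair $(M,E)$ *logarithmically parallelizable* if $M$ is a connected compact complex manifold, $E$ is a simple normal crossing divisor, and $T_M(-\log E)$ is trivial. The simply connected Lie group $G$ with Lie algebra $\mathfrak g=H^0(M,T_M(-\log E))$ then acts on $M$, and $M\setminus E$ is its quotient by a discrete subgroup (cf. [Wa54], [W04]). Every semi-Abelian variety and every compact quotient $G/\Gamma$ arises in this way.

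**Corollary.** *Let $(M,E)$ be logarithmically parallelizable. Let $f:\mathbf C\to M\setminus E$ be holomorphic, and let $Z$ be the smallest analytic subset of $M$ containing its image.*

(i) *$Z\setminus E$ is an orbit of a connected complex Lie subgroup of $G$.*

(ii) *If $f$ omits a hypersurface $\Delta$ of $M$, then this whole orbit is disjoint from $\Delta$.*

For projective manifolds the bound on the number of one-forms is due to Bloch [B26], Ochiai [O77] and Kawamata [K80], and in the logarithmic case to Noguchi [N81]. Noguchi–Winkelmann [NW02] extended it to Kähler manifolds. The second assertion of (i) is, for projective $X$, a consequence of Noguchi–Winkelmann–Yamanoi [NWY07]. Part (ii) of the Corollary is Lang's conjecture, proved by Siu–Yeung [SY96] for Abelian varieties and by Noguchi [N98] for semi-Abelian varieties. For non-commutative $G$, hypersurfaces and subvarieties of $G/\Gamma$ were studied in [HM83] and [HW93], and the analogue of Bloch's theorem is considered in Winkelmann's memoir [W98]. I know of no earlier proof for arbitrary $G$.

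Non-closed forms do not come from an Albanese map, so the classical proofs do not apply to them. The new point is Proposition (1.3): *global logarithmic forms induce at most one form of top degree on the fibres of the algebraic reduction, up to a constant independent of the fibre.* We prove it with fibre integrals of the kind used by Fujita [F78] in the Kähler case. The rest is a reduction to the algebraic theorems just quoted.

This falls short of the central problem of the subject. The Green–Griffiths–Lang conjecture, recently proved for surfaces in [GHX26], remains open in higher dimensions, and the present results add nothing to it for projective manifolds.

## §1. Algebraic reduction and logarithmic forms

No entire curve is assumed to exist in this section.

We may replace $X$ by a smooth modification on which the reduced inverse image of $D$ has simple normal crossings. This changes neither $\mathcal M(X)$ nor the spaces of logarithmic forms. We may therefore assume that the algebraic reduction is a surjective holomorphic map onto a projective manifold (cf. [U75]):
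$$
\pi:X\to Y,\qquad \pi^*\mathbf C(Y)=\mathcal M(X),\qquad m=\dim Y,\quad r=n-m. \tag{1.1}
$$

**Lemma (1.2).** *Let $p:W\to C$ be a surjective holomorphic map from a connected compact complex manifold of dimension $r+1$ to a compact Riemann surface. Let $B\subset W$ be a simple normal crossing divisor, and let $\mu_0,\mu_1\in H^0(W,\Omega^r_W(\log B))$. Suppose that*
$$
d\mu_j=p^*\theta_j\wedge\mu_j\quad(j=0,1),\qquad
p^*dt\wedge\mu_1=(\varphi\circ p)\,p^*dt\wedge\mu_0\not\equiv0,
$$
*where $t$ is a local coordinate, the $\theta_j$ are meromorphic one-forms on $C$, and $\varphi$ is a meromorphic function on $C$. Then $\varphi$ is constant.*

*Proof.* We use induction on $r$. If $r=0$, the $\mu_j$ are holomorphic functions, hence constants, and so is $\varphi$.

Call a component of $B$ horizontal if it maps onto $C$. Suppose that $p^*dt\wedge\mu_0$ has a pole along a horizontal component $B_1$, locally $\{z=0\}$. Write $\mu_j=\nu_j\wedge dz/z+\nu_j'$, where $\nu_j,\nu_j'$ have no pole along $B_1$. The residues $\nu_j|_{B_1}$ are global logarithmic $(r-1)$-forms on $B_1$. They satisfy the hypotheses for $p|_{B_1}$, with the same $\theta_j$ and $\varphi$, so the induction applies.

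Assume from now on that $p^*dt\wedge\mu_0$, and hence $p^*dt\wedge\mu_1$, has no horizontal pole. Remove finitely many points from $C$ to obtain an open set $C^\circ$ over which:

- $p$ and its restrictions to the strata of $B$ are submersions;
- the $\theta_j$ and $\varphi$ are holomorphic;
- neither $\mu_j$ restricts to zero on a fibre $W_t$.

Each $\mu_j$ restricts to a holomorphic form on $W_t$ for $t\in C^\circ$. Thus
$$
V_j(t)=i^{r^2}\int_{W_t}\mu_j\wedge\bar\mu_j
$$
is a positive smooth function on $C^\circ$, and $V_1=|\varphi|^2V_0$. It suffices to show that each $V_j$ is constant. We drop the index $j$.

First we show that $\log V$ is harmonic. By a partition of unity, lift $\partial/\partial t$ locally over $C^\circ$ to a smooth section $v$ of $T_W(-\log B)$. The flows of its real and imaginary parts preserve $B$ and map fibres to fibres. Hence $\partial V/\partial t$ is the integral of $i^{r^2}L_v(\mu\wedge\bar\mu)$ over $W_t\setminus B$. Since $v$ has type $(1,0)$, Cartan's formula gives $L_v\bar\mu=0$. On the fibre it also gives
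$$
L_v\mu\wedge\bar\mu=\theta(\partial/\partial t)\,\mu\wedge\bar\mu+d\xi,
\qquad \xi=(\iota_v\mu)\wedge\bar\mu .
$$

We claim that $d\xi$ has integral zero. Let $\chi$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\chi_\varepsilon=\prod_l\chi(\|s_l\|/\varepsilon)$, where the sections $s_l$ define the components of $B$. As $\xi$ has type $(r-1,r)$, Stokes' theorem gives
$$
\int_{W_t}\chi_\varepsilon\,d\xi=-\int_{W_t}\partial\chi_\varepsilon\wedge\iota_v\mu\wedge\bar\mu .
$$
Both $\partial\chi_\varepsilon$ and $\iota_v\mu$ have bounded coefficients in a logarithmic frame, uniformly in $\varepsilon$, and $\bar\mu$ is smooth on $W_t$. Where $B=\{z_1\cdots z_k=0\}$, the right-hand integrand is therefore dominated by a constant times the integrable function $|z_1\cdots z_k|^{-1}$. It tends to zero pointwise off $B$, which proves the claim. Thus $\partial\log V=\theta$, and $\log V$ is harmonic on $C^\circ$.

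Next let $t$ be a coordinate centred at a point $c\in C\setminus C^\circ$. After blowing up over $c$, we may suppose that $B\cup p^{-1}(c)$ has simple normal crossings. Near this fibre $p^*(dt/t)\wedge\mu$ is a logarithmic form of top degree, and its poles lie in $p^{-1}(c)$. By Fubini's theorem, for small $\delta$,
$$
\int_{0<|t|<\delta}V(t)\,|t|^{2\varepsilon-2}\,i\,dt\wedge d\bar t<\infty
\qquad\text{for every }\varepsilon>0 .
$$
The function $V$ is subharmonic. The mean value inequality on the disc of radius $|t|/2$ about $t$ gives $V(t)\le C_\varepsilon|t|^{-2\varepsilon}$. Apply the maximum principle to $\log V+3\varepsilon\log|t|$ and let $\varepsilon\to0$. We find that $\log V$ is bounded above near $c$. It therefore extends to a subharmonic function on the compact surface $C$, and is constant. *Q.E.D.*

**Proposition (1.3).** *In the situation (1.1), let $\mu_0,\mu_1\in H^0(X,\Omega^r_X(\log D))$, and suppose that $\mu_0$ is non-zero on the general fibre of $\pi$. Then there is a constant $c$ such that $\mu_1-c\mu_0$ restricts to zero on the general fibre.*

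*Proof.* We may assume that $\mu_1$ is also non-zero on the general fibre. Fix a rational $m$-form $\tau\ne0$ on $Y$. By (1.1),
$$
\mu_1\wedge\pi^*\tau=(\varphi\circ\pi)\,\mu_0\wedge\pi^*\tau
$$
for some $\varphi\in\mathbf C(Y)$. Suppose that $\varphi$ is not constant, so that $m\geq1$.

For a rational $(m-1)$-form $\sigma$ on $Y$, the quotient
$$
(d\mu_j\wedge\pi^*\sigma)/(\mu_j\wedge\pi^*\tau)
$$
is a meromorphic function on $X$. Again by (1.1) it lies in $\mathbf C(Y)$, and it is $\mathbf C(Y)$-linear in $\sigma$. Hence there is a rational one-form $\theta_j$ on $Y$ such that
$$
(d\mu_j-\pi^*\theta_j\wedge\mu_j)\wedge\pi^*\sigma=0\qquad\text{for all }\sigma. \tag{1.4}
$$

Cut $Y$ by $m-1$ general hyperplanes to obtain a smooth curve $C$ on which $\varphi$ is non-constant and the $\theta_j$ are defined. By Bertini's theorem $\pi^{-1}(C)$ is smooth and transversal to the strata of $D$. Let $W$ be a component which maps onto $C$ and on whose general fibre $\mu_0$ is non-zero. In (1.4) take for $\sigma$ the exterior product of the differentials of affine equations of the hyperplanes. This gives $d\mu_j=\pi^*\theta_j\wedge\mu_j$ on $W$, contradicting Lemma (1.2). *Q.E.D.*

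Let $\mathfrak b\subset H^0(X,\Omega^1_X(\log D))$ be the space of forms which restrict to zero on the general fibre of $\pi$.

**Proposition (1.5).** *Let $\mathfrak a$ be a space of logarithmic one-forms.*

(i) *If $\mathfrak a$ spans the cotangent space at some point of $X\setminus D$, then $\mathfrak a\cap\mathfrak b$ has codimension $r$ in $\mathfrak a$.*

(ii) *If $\mathfrak a$ consists of closed forms, this codimension is at most $r$.*

*Proof.* Choose a maximal family $\omega_1,\dots,\omega_k\in\mathfrak a$ whose restrictions to the fibre are linearly independent at a general point of $X$. Then $k\le r$. By Cramer's rule and (1.1), every $\omega\in\mathfrak a$ satisfies
$$
\omega=\sum_{l=1}^k\varphi_l(y)\,\omega_l\quad\text{on }F_y=\pi^{-1}(y) \tag{1.6}
$$
for general $y$, with $\varphi_l\in\mathbf C(Y)$. It suffices to prove that the $\varphi_l$ are constants, for then the codimension is $k$.

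In case (i) we have $k=r$. Apply Proposition (1.3) to $\omega_1\wedge\dots\wedge\omega_r$ and to the same product with $\omega_l$ replaced by $\omega$.

In case (ii) restrict to a small ball in $Y$ over which $(X,D)$ is differentiably trivial. The classes of $\omega$ and of the $\omega_l$ in $H^1(F_y\setminus D,\mathbf C)$ are independent of $y$, since these forms are closed. A closed logarithmic one-form on $F_y$ with zero periods has no residues. It is thus the differential of a holomorphic function on $F_y$, and vanishes. Hence the classes of the $\omega_l$ are linearly independent, and (1.6) shows that the $\varphi_l$ are constant. *Q.E.D.*

**Lemma (1.7).** *There are a semi-Abelian variety $A$ and a rational map $\alpha:Y\dashrightarrow A$ such that $a=\alpha\circ\pi$ is holomorphic on $X\setminus D$, and $a^*$ maps the invariant one-forms of $A$ isomorphically onto $\mathfrak b$.*

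*Proof.* Let $y_1,\dots,y_m$ be a transcendence basis of $\mathbf C(Y)$. A form in $\mathfrak b$ is a combination of the $\pi^*dy_l$ with coefficients in $\mathcal M(X)$. By (1.1) it equals $\pi^*\eta$ for a rational one-form $\eta$ on $Y$. After modifying $Y$ and $X$, the poles of all these $\eta$ lie in a simple normal crossing divisor $\Sigma\subset Y$.

Each component of $\Sigma$ is dominated by a component of $\pi^{-1}(\Sigma)$. At a general point of the latter, $\pi$ has the form $z\mapsto(z_1^e,z_2,\dots,z_m)$. Since $\pi^*\eta$ has at most a logarithmic pole there, the same holds for $\eta$. Thus $\eta\in H^0(Y,\Omega^1_Y(\log\Sigma))$.

Let $Y\setminus\Sigma\to A'$ be the quasi-Albanese map. It identifies the invariant one-forms of $A'$ with $H^0(Y,\Omega^1_Y(\log\Sigma))$, and these forms are closed ([D71], [I76]). Let $P$ be a component of $\pi^{-1}(\Sigma)$ not contained in $D$. A small loop around $P$ maps to an integral combination of loops around components of $\Sigma$. It therefore determines a cocharacter $\lambda_P$ of the maximal torus of $A'$. The pull-back of an invariant form has no pole along $P$ exactly when its residue there is zero, that is, when the form vanishes on $\lambda_P$.

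Let $A$ be the quotient of $A'$ by the subtorus generated by all the $\lambda_P$. Its invariant forms pull back isomorphically onto $\mathfrak b$. These pull-backs are closed and holomorphic on $X\setminus D$, so their local primitives extend $a$ holomorphically to $X\setminus D$. *Q.E.D.*

The last argument also shows that $a$ is holomorphic on the original $X\setminus D$, before any modification.

## §2. Proof of Main Theorem

We use three known theorems about a semi-Abelian variety $A$.

- **(A)** The algebraic Zariski closure of an entire curve in $A$ is a translate of a semi-Abelian subvariety [N81].
- **(B)** If a normal variety is finite and surjective over $A$ and contains a Zariski dense entire curve, then it is étale over $A$, hence semi-Abelian. Indeed, its logarithmic Kodaira dimension is zero by [NWY07], and [K81] then applies.
- **(C)** A Zariski dense entire curve in $A$ meets every non-zero effective algebraic divisor [N98].

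The curve $f$ lifts to the modifications used in §1. Let $a=\alpha\circ\pi$ be as in Lemma (1.7). The curve $a\circ f$ is Zariski dense in the closure of $\alpha(Y)$, which by (A) is a translate of a semi-Abelian subvariety. No non-zero invariant form vanishes on this translate, so it is all of $A$. Hence
$$
\dim\mathfrak b=\dim A\le m. \tag{2.1}
$$
In both cases of the theorem, Proposition (1.5) now gives $\dim\mathfrak a\le m+r=n$. This proves (ii).

In case (i) we also have $\dim\mathfrak a\ge n$. So $\dim\mathfrak a=n$, equality holds in (2.1), and $\alpha$ is dominant and generically finite. Let $A_1$ be the normalization of $A$ in $\mathbf C(Y)$. A meromorphic function integral over the holomorphic functions is holomorphic, so $a$ lifts to a holomorphic map $X\setminus D\to A_1$. The image of $f$ in $A_1$ is Zariski dense. By (B), $A_1$ is semi-Abelian, and its function field is $\mathcal M(X)$. Replacing $A$ by $A_1$ proves (i). *Q.E.D.*

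Note that the invariant forms of $A_1$ still pull back isomorphically onto $\mathfrak b$.

For the Corollary we need to construct meromorphic functions with prescribed poles. The use of finite-dimensional cohomology for this purpose is familiar from [Kr75].

**Lemma (2.2).** *Let $Z$ be an irreducible analytic subset of a compact complex manifold $M$, and let $v$ be a holomorphic vector field on $M$ tangent to $Z$. Let $\Delta\not\supset Z$ be a hypersurface, and let $P$ be a component of $Z\cap\Delta$ to which $v$ is not tangent. Then there is a meromorphic function $\psi$ on $Z$, holomorphic outside $\Delta$, which has a pole along $P$ and satisfies $v\psi\not\equiv0$.*

*Proof.* The flow of $v$ preserves each component of the singular locus of $Z$. Since $P$ has codimension one in $Z$ and is not preserved, $Z$ is smooth at a general point of $P$. Near such a point choose coordinates with $v=\partial/\partial z_1$ and $P=\{z_1=0\}$.

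Let $s_\lambda$ be local equations of $\Delta$, and put
$$
\psi_{k,\lambda}=v^{k-1}(vs_\lambda/s_\lambda)|_Z,\qquad k=1,2,\dots .
$$
This function has a pole of order exactly $k$ along $P$. The differences $\psi_{k,\lambda}-\psi_{k,\lambda'}$ are holomorphic, and define a class in the finite-dimensional space $H^1(Z,\mathcal O_Z)$. Some non-trivial finite linear combination of these classes vanishes. After holomorphic corrections, the corresponding combinations of the $\psi_{k,\lambda}$ glue to a meromorphic function $\psi$. It has a pole along $P$, and $v\psi$ has a pole of higher order. *Q.E.D.*

*Proof of the Corollary.* We may assume that $f$ is non-constant. Take a resolution $X\to Z$ which is an isomorphism over the smooth part of $Z\setminus E$, and on which the reduced inverse image $D$ of $E$ has simple normal crossings. Then $f$ lifts to a Zariski dense curve in $X\setminus D$.

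The pull-backs of the forms in $\mathfrak g^*=H^0(M,\Omega^1_M(\log E))$ span the cotangent space at a general point of $X$. By the Main Theorem,
$$
\dim H^0(X,\Omega^1_X(\log D))=n=\dim Z. \tag{2.3}
$$
So the forms in $\mathfrak g^*$ with zero pull-back make up a subspace of codimension $n$. Its annihilator $\mathfrak h\subset\mathfrak g$ has dimension $n$ and, under the trivialization of the tangent bundle, equals $T_zZ$ at every smooth point of $Z\setminus E$. Thus $\mathfrak h$ consists exactly of the fields in $\mathfrak g$ tangent to $Z$, and is a subalgebra.

The corresponding connected subgroup $H$ acts on $Z\setminus E$ with $n$-dimensional orbits. The singular locus of $Z\setminus E$ is $H$-invariant and of smaller dimension, hence empty. All orbits are then open in the connected manifold $Z\setminus E$, which proves (i).

Now $X\setminus D=Z\setminus E$. By (2.3), a basis of the logarithmic one-forms is a frame at every point of $X\setminus D$. Consequently the map $a:X\setminus D\to A$ of the Main Theorem is a submersion.

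Suppose that $f$ omits $\Delta$ and that a component $P$ of $Z\cap\Delta$ meets $Z\setminus E$. Some $v\in\mathfrak h$ is not tangent to $P$. The function of Lemma (2.2) is of the form $\psi=\psi'\circ a$ with $\psi'\in\mathbf C(A)$. Since $a$ is a submersion, the polar set of $\psi$ in $Z\setminus E$ is the inverse image of the polar divisor $\Delta'$ of $\psi'$ in $A$. Hence $\Delta'\neq0$ and $a^{-1}(\Delta')\subset\Delta$. The Zariski dense curve $a\circ f$ thus omits $\Delta'$, contrary to (C). This proves (ii). *Q.E.D.*

## §3. Subvarieties of logarithmically parallelizable manifolds

The results of §1 also describe subvarieties which contain no dense entire curve. For the compact case, compare the fibration by parallelizable manifolds in [HW93].

**Theorem (3.1).** *Let $(M,E)$ be logarithmically parallelizable. Let $Z\not\subset E$ be an irreducible analytic subset of dimension $n$ and algebraic dimension $m$.*

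(i) *There is a connected complex Lie subgroup $H\subset G$ of dimension $n-m$ which preserves $Z$ and every meromorphic function on $Z$.*

(ii) *The algebraic reduction of $Z$ admits a generically finite rational map into a semi-Abelian variety.*

(iii) *For every hypersurface $\Delta\not\supset Z$, the set $Z\cap\Delta$ is $H$-invariant. In particular, if $m<n$, every point of $Z\setminus(E\cup\Delta)$ lies on a non-constant entire curve in $Z\setminus(E\cup\Delta)$.*

*Proof.* Resolve $Z$ as in §2, and apply Proposition (1.5)(i) to the image of $\mathfrak g^*$. The forms in $\mathfrak g^*$ which vanish on the general fibre of the algebraic reduction have an annihilator $\mathfrak h\subset\mathfrak g$ of dimension $n-m$. At a general point of $Z$, it equals the tangent space to the fibre. Therefore $\mathfrak h$ consists exactly of the fields in $\mathfrak g$ which are tangent to $Z$ and annihilate $\mathcal M(Z)$. It is a subalgebra, and (i) follows.

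At a general point, the forms in $\mathfrak b$ span the conormal space of the fibre. So the map of Lemma (1.7) has rank $m$, which is (ii).

By Lemma (2.2), every $v\in\mathfrak h$ is tangent to every component of $Z\cap\Delta$. The orbits of a non-zero $v\in\mathfrak h$ give the curves in (iii). *Q.E.D.*

Finally we show that Bloch's theorem in its original form fails on general compact complex manifolds.

**Example (3.2).** Let $\Gamma\subset SL_2(\mathbf C)$ be a cocompact lattice, and put $F=SL_2(\mathbf C)/\Gamma$. The entries of
$$
dg\cdot g^{-1}=\begin{pmatrix}\omega_0&\omega_+\\ \omega_-&-\omega_0\end{pmatrix}
$$
descend to a frame $\omega_0,\omega_+,\omega_-$ of $\Omega^1_F$. Fix $k\ge2$, and glue two copies of $\mathbf C\times F$ over $\mathbf C^*$ by
$$
t'=1/t,\qquad g'=\operatorname{diag}(t^{-k},t^{k})\,g .
$$
We obtain a compact fourfold $X$, fibred over $\mathbf P^1$ with fibre $F$. Let $D$ be the sum of the fibres over $0$ and $\infty$. On the overlap,
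$$
\omega_+'=t^{-2k}\omega_+,\qquad \omega_0'=\omega_0-k\,dt/t .
$$
Hence the forms
$$
t^j\omega_+=(t')^{2k-j}\omega_+',\qquad 0\le j\le2k,
$$
are holomorphic on $X$, and $h^0(X,\Omega^1_X)\ge2k+1>4$. Together with the logarithmic forms $dt/t$ and $\omega_0$, they span a hyperplane in every cotangent space of $X\setminus D$.

On the other hand $X\setminus D=\mathbf C^*\times F$. The exponential map of $\mathbf C^*\times SL_2(\mathbf C)$ gives a holomorphic map $\mathbf C^4\to X\setminus D$ whose image contains an open set. By interpolation there is an entire curve with dense image in $\mathbf C^4$. Its composition with this map is Zariski dense in $X$.

Thus the bound $\dim\mathfrak a\le n$ fails for general holomorphic one-forms, and also for logarithmic one-forms which span a hyperplane. Products with complex tori give the same conclusions in every dimension $n\ge4$.
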